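# Gaussian fluctuations and sharp rates for Kac's model of the Landau–Coulomb equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Kac's conservative $N$-particle system for the homogeneous Landau equation with the unregularized Coulomb kernel. For every Schwartz initial density and on every finite time interval, we prove a functional central limit theorem for the empirical measure. We show that propagation of chaos holds at the sharp rate $1/N$ for smooth observables, and we compute the coefficient of $1/N$. We also obtain the optimal rates $N^{-1/3}$ in Wasserstein distance and $N^{-1/2}$ in $H^{-s}$ for $s>3/2$, and we show that the singular particle system is strongly well posed.

## 1. Introduction

### 1.1. The model

For $z\in\mathbb R^3\setminus\{0\}$ let $a(z)=|z|^{-3}(|z|^2I-z\otimes z)$ and $b(z)=\nabla\cdot a(z)=-2|z|^{-3}z$. The Landau–Coulomb equation is
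$$\partial_tf=\nabla\cdot\big((a*f)\nabla f-(b*f)f\big).$$
Kac's particle system for it is
$$dV_i=\frac2N\sum_{j\ne i}b(V_i-V_j)\,dt+\sqrt{\frac2N}\sum_{j\ne i}a(V_i-V_j)^{1/2}\,dZ_{ij},\qquad 1\le i\le N.\tag{1.1}$$
Here $(Z_{ij})_{i<j}$ are independent Brownian motions in $\mathbb R^3$, and $Z_{ji}=-Z_{ij}$.

Throughout, **$f_0$ is a probability density in the Schwartz class $\mathcal S$**, the $V_i(0)$ are independent with law $f_0$, and $T<\infty$ is fixed. We write
$$\mu_t=\frac1N\sum_i\delta_{V_i(t)},\qquad g_t=\mu_t-f_t .$$

### 1.2. Previous results

Rates of convergence were proved for Maxwell molecules by Carrapatoso [C] and for hard potentials by Fournier and Guillin [FG]. In the Coulomb case the following is known.

- Miot, Pulvirenti and Saffirio [MPS] (for a regularized model) and Carrillo and Guo [CG] derived the Landau hierarchy. The latter showed that the $N$-particle Fisher information decreases. They also posed the well-posedness of (1.1) as an open problem.
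- Feng and Wang [FW1], and independently Tabary [T] for a regularized system, proved propagation of chaos without a rate.
- The best quantitative result is due to Feng and Wang [FW2]. Suppose $f_0$ has a Gaussian upper bound and $|\nabla^k\log f_0|\le C\langle v\rangle^k$ for $k=1,2$. They bound the relative entropy of the $N$-particle law with respect to $f_t^{\otimes N}$ by $Ce^{Ct\sqrt{\log N}}$. This gives the rate $N^{-1/2}e^{Ct\sqrt{\log N}}$ for marginals in $L^1$. They also obtain the time-uniform rate $e^{-c(\log N)^{1/5}}$.

This entropy bound diverges with $N$, so it does not give tightness of $\sqrt N g$. A fluctuating Landau equation is derived formally from the particle system in [DHW]. To my knowledge, no central limit theorem, and no rate for marginals as fast as $N^{-1/2}$, has been proved for (1.1).

### 1.3. New results

Write $z=v-w$ and $L=(\nabla_v-\nabla_w)\cdot a(z)(\nabla_v-\nabla_w)$. Define
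$$K\phi=L\big(\phi(v)+\phi(w)\big)=a(z):\big(D^2\phi(v)+D^2\phi(w)\big)+2b(z)\cdot\big(\nabla\phi(v)-\nabla\phi(w)\big),$$
$$\Gamma(\phi,\psi)=\big(\nabla\phi(v)-\nabla\phi(w)\big)\cdot a(z)\big(\nabla\psi(v)-\nabla\psi(w)\big),\qquad\Gamma\phi=\Gamma(\phi,\phi).$$
Both are set to zero on the diagonal. The Landau equation reads $\frac d{dt}\langle f_t,\phi\rangle=\frac12\langle f_t^{\otimes2},K\phi\rangle$. The adjoint of its linearization is
$$A_t\phi(v)=\int K\phi(v,w)f_t(w)\,dw .$$
For $s\le t$, let $\phi_s=P_{s,t}\phi$ solve $\partial_s\phi_s+A_s\phi_s=0$ with $\phi_t=\phi$. Put
$$H_t=-(P_{0,t}^*f_0)^{\otimes2}+\int_0^t(P_{s,t}^*)^{\otimes2}L(f_s\otimes f_s)\,ds .$$
Section 3 shows that these objects are well defined.

**Theorem 1 (well-posedness).** For every $N\ge2$, (1.1) has a pathwise unique global strong solution. Almost surely, no two velocities ever coincide.

**Theorem 2 (central limit theorem).** The process $\sqrt N g$ converges in law in $C([0,T];\mathcal S')$ to the centered Gaussian process $\xi$ whose covariance, for $t\le t'$, is
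$$\mathbb E\langle\xi_t,\phi\rangle\langle\xi_{t'},\psi\rangle=\operatorname{Cov}_{f_0}(P_{0,t}\phi,P_{0,t'}\psi)+\int_0^t\big\langle f_s^{\otimes2},\Gamma(P_{s,t}\phi,P_{s,t'}\psi)\big\rangle ds.\tag{1.2}$$

**Theorem 3 (sharp propagation of chaos).** For test functions in $C_b^\infty$, uniformly in $t\le T$,
$$\mathbb E\phi(V_1(t))=\langle f_t,\phi\rangle+\frac1{2N}\int_0^t\langle H_s,KP_{s,t}\phi\rangle\,ds+O(N^{-1-1/200}),\tag{1.3}$$
$$\operatorname{Cov}\big(\phi(V_1(t)),\psi(V_2(t))\big)=\frac1N\langle H_t+f_t^{\otimes2},\phi\otimes\psi\rangle+O(N^{-1-1/10}).\tag{1.4}$$
Moreover, for each fixed $k$,
$$\mathbb E\prod_{j\le k}\phi^j(V_j(t))=\prod_{j\le k}\langle f_t,\phi^j\rangle+O(1/N).$$

Let $G_r$ denote the kernel of $e^{r^2\Delta}$.

**Theorem 4 (optimal rates and local law).** For every $s>3/2$,
$$\sup_{t\le T}\mathbb E\,W_1(\mu_t,f_t)\le CN^{-1/3},\qquad\sup_{t\le T}\mathbb E\|g_t\|_{H^{-s}}^2\le C_sN^{-1}.$$
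For all $\eta,p>0$, with probability at least $1-C_{\eta,p}N^{-p}$,
$$\|G_r*g_t\|_\infty\le N^\eta(Nr^3)^{-1/2}\quad\text{for all }t\le T\text{ and }N^{-1/3}\le r\le1.\tag{1.5}$$

These rates are optimal. Every measure with $N$ atoms is at $W_1$-distance at least $cN^{-1/3}$ from a given bounded density. The rate in $H^{-s}$ is optimal by Theorem 2. Since $H_0=-f_0^{\otimes2}$, the coefficient of $1/N$ in (1.3) is $-t\langle\partial_tf|_{t=0},\phi\rangle+o(t)$, which does not vanish identically unless $f_0$ is stationary.

No positivity or logarithmic bound on $f_0$ is needed. The theorems concern finite times, and they do not supersede the total variation or time-uniform estimates of [FW2].

### 1.4. Method

We follow Kolokoltsov's approach to the central limit theorem for coagulation [K]; see also [MM] for Kac's program. One transports the observable by the derivative of the kinetic flow with respect to its initial datum, which here is $P_{s,t}^*$. Comparing generators then leaves a martingale and a defect that is quadratic in $g$.

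In [K] this defect is estimated by differentiating the flow at empirical measures. That step is unavailable for the Coulomb kernel, so we differentiate only at $f$ and use the same identity at every scale down to the interparticle distance $N^{-1/3}$. A bootstrap gives (1.5), and a second pass gives the $1/N$ expansion.

Close encounters are controlled in two ways. In probability we use reversibility, through the Feynman–Kac argument from hydrodynamic limits [KL] and the Lyons–Zheng decomposition [LZ]. In expectation we use the dissipation of Fisher information, following [GS, CG, T]. The form of the bootstrap, and the notation $\prec$ below, come from random matrix theory [EKY].

### 1.5. Quoted facts and conventions

We use two results on the Landau equation.

**(F1)** The equation has a global nonnegative solution $f\in C^1([0,T];\mathcal S)$, unique among bounded solutions. See [GL, Theorem 2.1] for local Schwartz solutions and their continuation, and [GS, GGL] for the absence of blow-up. Moreover $a*f_t\ge c\langle v\rangle^{-3}I$; see the proof of [HJL, Proposition 2.1].

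**(F2)** For smooth positive even functions $F=e^h$ on $S^2$,
$$\int F\big(|\nabla_\sigma^2h|^2+|\nabla_\sigma h|^2\big)\ge\frac{19}4\int F|\nabla_\sigma h|^2 .$$
This is from [GS]; see also [J, Theorem 1.1].

A quantity is *negligible* if it is $O(N^{-p})$ for every $p$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ if, for every $\eta>0$, $|X|\le N^\eta Y$ w.o.p. For deterministic quantities this means $|X|\le C_\eta N^\eta Y$. All such bounds are uniform in the times, scales and families of test functions involved.

Fix a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\chi_\lambda=\chi(|\cdot|/\lambda),\qquad\zeta_\lambda=\chi_{2\lambda}-\chi_\lambda,\qquad\ell=N^{-1/3},\qquad\omega(r)=(Nr^3)^{-1/2}.$$
When a cutoff multiplies a two-body kernel, its argument is $z$ unless stated otherwise.

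## 2. Close encounters

Let $\nabla_{ij}=\nabla_{v_i}-\nabla_{v_j}$ and $z_{ij}=v_i-v_j$, and let $L_{ij}$ be $L$ acting on $(v_i,v_j)$. Define
$$\mathcal L_\epsilon=\frac1N\sum_{i<j}\chi_\epsilon(z_{ij})L_{ij},\qquad\mathcal D_\epsilon(\Psi,\Psi')=\frac1N\sum_{i<j}\chi_\epsilon(z_{ij})\,\nabla_{ij}\Psi\cdot a(z_{ij})\nabla_{ij}\Psi'.$$
Write $\mathcal D_\epsilon\Psi=\mathcal D_\epsilon(\Psi,\Psi)$. Let $\mathcal L$ and $\mathcal D$ be the same expressions without the cutoff. Then $\mathcal L$ is the generator of (1.1), and the martingale part of $\Psi(V_t)$ has bracket $2\int\mathcal D\Psi\,dt$. With or without the cutoff,
$$\mathcal L_\epsilon\langle\mu,\phi\rangle=\tfrac12\langle\mu^{\otimes2},\chi_\epsilon K\phi\rangle,\qquad\mathcal D_\epsilon\langle\mu,\phi\rangle=\tfrac1{2N}\langle\mu^{\otimes2},\chi_\epsilon\Gamma\phi\rangle.\tag{2.1}$$

### Regularization

For $\kappa>0$, choose a smooth positive convex function $\varrho$ that is constant near $0$ and satisfies $\varrho(r)=r$ for $r\ge\kappa$. Then $\alpha=\varrho^{-3}$ satisfies $\alpha\le r^{-3}$ and $r|\alpha'|\le3\alpha$. Replace $|z|^{-3}$ by $\alpha(|z|)$ in $a$ and $b$. The resulting SDE has Lipschitz coefficients; call its solution $V^\kappa$.

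Its generator is the sum of the squares of the vector fields
$$N^{-1/2}\alpha(|z_{ij}|)^{1/2}(z_{ij}\times e_k)\cdot\nabla_{ij},\qquad i<j,\quad k=1,2,3 .$$
Each field is smooth, divergence free, and bounded with all its derivatives. It annihilates $|V|^2$ and its own $|z_{ij}|^2$.

Hence $|V^\kappa|$ is conserved. Also, $V^\kappa$ is reversible for the uniform probability measure $\Pi$ on any ball $\mathbb B=\{|V|^2\le e_0N\}$, and the regularized operators satisfy
$$\int u\,\mathcal L_\epsilon\Psi\,d\Pi=-\int\mathcal D_\epsilon(u,\Psi)\,d\Pi .$$
Since $|\mathbb B|\le e^{e_0N}\pi^{3N/2}$, there is $C_0=C_0(e_0,f_0)$ such that
$$1_{\mathbb B}\,f_0^{\otimes N}\le e^{C_0N}\Pi.\tag{2.2}$$
The density $F_t$ of $V_t^\kappa$ is symmetric and Schwartz, as its representation by the stochastic flow of these fields shows. Radial densities are stationary, so for all $p$,
$$F_t\le C_{N,p}\langle V\rangle^{-p}\quad\text{uniformly in }\kappa\text{ and }t.\tag{2.3}$$

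Start $V^\kappa$ from $\Pi$. Let $M$ and $\widehat M$ be the Dynkin martingales of a smooth function $u$ for the process and for its time reversal on $[0,h]$. Subtracting the two Dynkin formulas gives
$$2\big(u(V^\kappa_t)-u(V^\kappa_0)\big)=M_t-\widehat M_h+\widehat M_{h-t},\qquad t\le h.\tag{2.4}$$

### Proof of Theorem 1

Take $u=\chi_\kappa(z_{12})$. The pair $(1,2)$ does not contribute to $\mathcal Du$, because $a(z)z=0$. Therefore
$$\mathcal Du\le C\kappa^{-2}1_{|z_{12}|\le2\kappa}\sum_{k\ge3}\big(|z_{1k}|^{-1}+|z_{2k}|^{-1}\big),$$
and $\int(u^2+\mathcal Du)\,d\Pi\le C_{N,e_0}\kappa$. By (2.4), Doob's inequality and (2.2),
$$\mathbb P\Big(\min_{t\le T,\;i<j}|V_i^\kappa-V_j^\kappa|\le\kappa\Big)\le\mathbb P(V(0)\notin\mathbb B)+C_{N,e_0,T}\,\kappa .$$
Let $\kappa\to0$ and then $e_0\to\infty$. This shows that the left side tends to zero with $\kappa$.

The coefficients of (1.1) are smooth away from collisions. Its unique local solution agrees with $V^\kappa$ until two velocities come within distance $\kappa$. Since $T$ is arbitrary, the theorem follows. ∎

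Thus, for fixed $N$, the probability that $V=V^\kappa$ on $[0,T]$, with all velocities more than $\kappa$ apart, tends to one. Probability bounds that are uniform in $\kappa$ therefore pass to $V$. So do expectations of expressions with polynomial growth and singularities no worse than $\sum|z_{ij}|^{-2}$, since (2.3) makes them uniformly integrable. We prove the next two lemmas for the regularized system and use this remark.

From now on $e_0=1+\int|v|^2f_0$, so that $\Omega_0=\{V(0)\in\mathbb B\}$ holds w.o.p. We also use the inequality
$$\mathbb P\Big(\sup_{s\le t}|M_s|>x,\ [M]_t\le y\Big)\le2e^{-x^2/(2y)}\tag{2.5}$$
for continuous local martingales starting at zero.

**Lemma 2.1.** There is $C$ such that each of the following statements holds on $\Omega_0$, outside an event of probability at most $Ce^{-N}$. All parameters and test functions are deterministic.

(a) If $\phi$ is smooth and $h>0$, then
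$$\sup_{s\le t\le s+h}|\langle\mu_t-\mu_s,\phi\rangle|\le C\sqrt h\,\|\phi\|_{C^2}.$$

(b) If $s\mapsto\phi_s\in C^\infty$ is continuous and $\epsilon,y>0$, then
$$\int_0^t\langle\mu_s^{\otimes2},\chi_\epsilon\Gamma\phi_s\rangle ds\le y^2\quad\Longrightarrow\quad\Big|\int_0^t\langle\mu_s^{\otimes2},\chi_\epsilon K\phi_s\rangle ds\Big|\le Cy .$$

*Proof.* (a) We have $\Gamma\phi\le C\|\phi\|_{C^2}^2\min(|z|,|z|^{-1})$. So for $u=\langle\mu,\phi\rangle$, both martingales in (2.4) have bracket at most $Ch\|\phi\|_{C^2}^2/N$. Apply (2.5) to the stationary process and then use (2.2).

(b) Put $\Psi_s=\pm Ny^{-1}\langle\mu,\phi_s\rangle$ and $U_s=\mathcal L_\epsilon\Psi_s-\mathcal D_\epsilon\Psi_s$. For smooth $u$,
$$\int U_su^2\,d\Pi=-\int\big(2u\,\mathcal D_\epsilon(u,\Psi_s)+u^2\mathcal D_\epsilon\Psi_s\big)d\Pi\le\int\mathcal D_\epsilon u\,d\Pi\le\int\mathcal Du\,d\Pi .$$
Hence the backward equation $\partial_su+\mathcal Lu+U_su=0$ contracts $L^2(\Pi)$. The Feynman–Kac formula gives $\mathbb E_\Pi\exp\int_0^tU_s(V_s)\,ds\le1$.

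By (2.2) and Markov's inequality, $\int_0^tU_s\,ds\le(C_0+1)N$ on $\Omega_0$ for both signs, outside an event of probability $2e^{-N}$. By (2.1), this gives the claim with constant $2C_0+3$. ∎

In expectation, one gains a further factor $\epsilon$.

**Lemma 2.2.** Let $\Psi_s$ be smooth, with derivatives of order at most two bounded by a polynomial uniformly in $s$. Then
$$\Big|\mathbb E\int_0^t\mathcal L_\epsilon\Psi_s(V_s)\,ds\Big|^2\le C\epsilon^2N\,\mathbb E\int_0^t\mathcal D_\epsilon\Psi_s(V_s)\,ds .$$

*Proof.* Let $I(F)=\int|\nabla F|^2/F$. Taylor's formula and $f_0\ge0$ give
$$|\nabla f_0(v)|^2\le Cf_0(v)\Big(f_0(v)+\sup_{B(v,1)}|D^2f_0|\Big).$$
Thus $I(F_0)=NI(f_0)\le CN$. We claim that
$$\frac1N\sum_{i<j}\int_0^T\!\!\int\frac{\nabla_{ij}F_t\cdot a(z_{ij})\nabla_{ij}F_t}{|z_{ij}|^2F_t}\,dV\,dt\le\frac{I(F_0)}{10}.\tag{2.6}$$
To justify the computation, replace $F_t$ by the solution $F_t+\delta\langle V\rangle^{-3N-1}$. Its logarithm $h$ has bounded derivatives. At the end let $\delta\to0$, using Fatou's lemma and the subadditivity of $I$.

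Fix $i<j$. Use orthonormal coordinates consisting of $z_{ij}/\sqrt2=r\sigma$, with $\sigma\in S^2$, and $Y\in\mathbb R^{3N-3}$. Then $L_{ij}=\beta(r)\Delta_\sigma$ with $\beta(r)=4\alpha(\sqrt2r)$. The function $F$ is even in $\sigma$, and
$$I(F)=\int F\big(|\nabla_Yh|^2+(\partial_rh)^2+r^{-2}|\nabla_\sigma h|^2\big).$$
Put $J=\int\beta r^{-2}F|\nabla_\sigma h|^2$. The derivatives of these three terms in the direction $\beta\Delta_\sigma F$ are, respectively,
$$-2\int\beta F|\nabla_\sigma\nabla_Yh|^2\le0,$$
$$-2\int\beta F|\nabla_\sigma\partial_rh|^2-2\int\beta'F\,\nabla_\sigma\partial_rh\cdot\nabla_\sigma h\le\int\frac{\beta'^2}{2\beta}F|\nabla_\sigma h|^2\le\frac92J,$$
$$-2\int\beta r^{-2}F\big(|\nabla_\sigma^2h|^2+|\nabla_\sigma h|^2\big)\le-\frac{19}2J .$$
The last line uses (F2). Their sum is at most
$$-5J=-10\int|z_{ij}|^{-2}F\,\nabla_{ij}h\cdot a(z_{ij})\nabla_{ij}h .$$
Summing over pairs and integrating in time proves (2.6).

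Finally, $\mathbb E\mathcal L_\epsilon\Psi_s=-\int\mathcal D_\epsilon(\Psi_s,F_s)\,dV$. Apply Cauchy–Schwarz, the bound $\chi_\epsilon(z)\le4\epsilon^2|z|^{-2}$, and (2.6). ∎

**Lemma 2.3.** $\sup_{t\le T}\max_i|V_i(t)|\prec1$.

*Proof.* Let $m_p(t)=\langle\mu_t,\langle v\rangle^p\rangle$. Since $\max_i|V_i|\le(Nm_p)^{1/p}$, it suffices to prove $\sup_tm_p\prec1$ for every integer $p\ge2$. For $p=2$ this is conservation of energy.

Assume it for $p-1$, and take $\phi=\langle v\rangle^p$. From $|\nabla\phi(v)-\nabla\phi(w)|\le C|z|(\langle v\rangle+\langle w\rangle)^{p-2}$ we get
$$\langle\mu^{\otimes2},(1-\chi_1)|K\phi|\rangle\le Cm_{p-2},\qquad\langle\mu^{\otimes2},\chi_1\Gamma\phi\rangle\le Cm_{p-2}^2,$$
$$N^{-1}\langle\mu^{\otimes2},\Gamma\phi\rangle\le CN^{-1}m_{2p-2}\le Cm_{p-1}^2 .$$
Also $m_p(0)\prec1$. Itô's formula, Lemma 2.1(b) and (2.5) now give $m_p(t)\prec1$ for each $t$.

Take a union bound over a time grid of mesh $N^{-2p}$. Between grid points, use Lemma 2.1(a) with $\phi$ cut off outside $|v|^2\le e_0N$. ∎

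By a diagonal argument there is a deterministic $R=R_N\ge2$, with $R\prec1$, such that:

- w.o.p., all particles stay in $B_R$ during $[0,T]$;
- $\sup_{t\le T}\sup_{|v|\ge R/2}\langle v\rangle^pf_t(v)$ is negligible for every $p$.

We fix such an $R$. Any larger sequence that is $\prec1$ works equally well.

## 3. The linearized flow

Let $\mathcal T=\{\phi:\langle v\rangle^{-4}\phi\in H^k\text{ for all }k\}$. The next definitions concern deterministic smooth functions, which may depend on $N$, and scales $N^{-1}\le r\le1$.

- $\phi$ is a *probe of scale $r$* if $\|\langle v\rangle^{-4}D^k\phi\|_{L^1}\prec r^{-k}$ for every $k$.
- $\phi$ is *$r$-smooth* if $\|D^k\phi\|_{L^1(B_{10R})}\prec r^{-k}$ and $|D^k\phi|\le N^{C_k}\langle v\rangle^4$ for every $k$.

The functions $G_r(\cdot-x)$ are probes of scale $r$. Bounded subsets of $C_b^\infty$ consist of probes of scale $1$. By Sobolev embedding, a probe of scale $r$ satisfies $\|\langle v\rangle^{-4}\phi\|_{H^k}\prec r^{-k-3/2}$.

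Given $r$ and $t$, we always write
$$\rho_s=\min\{1,(r^2+t-s)^{1/2}\},\qquad\text{so that}\quad\int_0^t\rho_s^{-k}\,ds\prec r^{2-k}\quad(k\ge2).\tag{3.1}$$

**Lemma 3.1.** The backward equation defining $P_{s,t}$ is uniquely solvable in $\mathcal T$. For $m\ge4$ and $k\ge0$,
$$\|\langle v\rangle^{-m}P_{s,t}\phi\|_{H^k}\le C_{k,m}\|\langle v\rangle^{-m}\phi\|_{H^k}.\tag{3.2}$$
If $\phi$ is a probe of scale $r$, then $P_{s,t}\phi$ is $\rho_s$-smooth.

*Proof.* Integrating by parts and using $\nabla\cdot b=-8\pi\delta_0$ gives
$$A\phi=(a*f):D^2\phi+2(b*f)\cdot\nabla\phi+8\pi f\phi+\sum_{i,j}a_{ij}*(\phi\,\partial_{ij}f).$$
So $u(\tau)=\langle v\rangle^{-m}\phi_{t-\tau}$ solves
$$\partial_\tau u=\nabla\cdot\big((a*f)\nabla u\big)+b_m\cdot\nabla u+c_mu+S_mu ,$$
where all coefficients are bounded with all their derivatives, and
$$S_mu=\langle v\rangle^{-m}\sum_{i,j}a_{ij}*\big(\langle\cdot\rangle^mu\,\partial_{ij}f\big).$$
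The kernel of $S_m$ is bounded by $C\langle v\rangle^{-4}|v-w|^{-1}\langle w\rangle^{-4}$. By Schur's test and the Leibniz rule, $S_m$ is bounded on $L^1$ and on every $H^k$.

Kato's inequality gives $\|u(\tau)\|_{L^1}\le C\|u(0)\|_{L^1}$. The $H^k$ energy estimate and (F1) give
$$\frac d{d\tau}\|u\|_{H^k}^2\le-c\|\langle v\rangle^{-3/2}u\|_{H^{k+1}}^2+C\|u\|_{H^k}^2.\tag{3.3}$$
Indeed, apart from the dissipation, the only terms containing $k+1$ derivatives have the form $\int h\,\partial^\gamma u\,\partial^{\gamma'}u$, with $h\in C_b^\infty$, $|\gamma|=k$ and $|\gamma'|=k+1$. Exchanging the two multi-indices takes $2k+1$ integrations by parts. Such a term therefore equals its own negative up to $O(\|u\|_{H^k}^2)$.

These estimates are unaffected by adding a viscosity $\delta\Delta u$. They give existence, uniqueness and (3.2).

Now let $\phi$ be a probe, and put $X_k=\|\langle v\rangle^{-4-3k/2}\phi_{t-\tau}\|_{H^k}^2$. By (3.3), $X_k'\le-cX_{k+1}+CX_k$. For $\delta=\delta(n)$ small enough, Gronwall's lemma applies to
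$$\sum_{k\le n}\delta^k(r^2+\tau)^kX_k ,$$
whose initial value is $\prec r^{-3}$. Since $R\prec1$, we obtain
$$\|\phi_s\|_{L^1(B_{10R})}\prec1,\qquad\|\phi_s\|_{W^{n,1}(B_{10R})}\prec r^{-3/2}\rho_s^{-n}.$$
Interpolation gives $\|D^k\phi_s\|_{L^1(B_{10R})}\prec r^{-3k/(2n)}\rho_s^{-k}$. Since $n$ is arbitrary and $r\ge N^{-1}$, the power of $r$ can be dropped. The required pointwise bounds follow from (3.2). ∎

Let $\Sigma_t(\phi,\psi)$ denote the right side of (1.2) with $t'=t$.

**Lemma 3.2.** For every $m$, the function $\langle v\rangle^m\langle w\rangle^mH_t$ is bounded in $L^2(\mathbb R^6)$ uniformly in $t\le T$. For $\phi,\psi\in\mathcal T$,
$$\Sigma_t(\phi,\psi)=\langle f_t,\phi\psi\rangle+\langle H_t,\phi\otimes\psi\rangle,\qquad\Sigma_t(\phi,\phi)\le C_m\|\langle v\rangle^{-m}\phi\|_{L^2}^2.\tag{3.4}$$

*Proof.* The vector $(\nabla_v-\nabla_w)(f\otimes f)$ vanishes on the diagonal. Hence $|L(f\otimes f)|$ is at most $|z|^{-1}$ times a rapidly decreasing function. Since $|z|^{-1}$ is locally square integrable, the first claim follows from the adjoint of (3.2) with $k=0$.

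Let $\Phi=\phi_s(v)+\phi_s(w)$ and $\Psi=\psi_s(v)+\psi_s(w)$. Integrate the identity
$$L(\Phi\Psi)=\Phi K\psi_s+\Psi K\phi_s+2\Gamma(\phi_s,\psi_s)$$
against $f_s^{\otimes2}$. Using the equations for $f_s$, $\phi_s$ and $\psi_s$, we get
$$\langle f_s^{\otimes2},\Gamma(\phi_s,\psi_s)\rangle=\frac d{ds}\langle f_s,\phi_s\psi_s\rangle+\langle L(f_s\otimes f_s),\phi_s\otimes\psi_s\rangle .$$
There is no boundary term at the diagonal, because $a(z)z=0$. Integrating in $s$ proves the identity in (3.4), and the bound follows. ∎

## 4. Estimates at a fixed time

Define
$$\Theta_t=1+\sup_{\ell\le r\le1}\frac{\|G_r*g_t\|_\infty}{\omega(r)},\qquad\mathcal R_\epsilon(\phi)=\langle g^{\otimes2},K\phi\rangle-\langle\mu^{\otimes2},\chi_\epsilon K\phi\rangle .$$
This section is deterministic, and we drop the time index.

**Lemma 4.1.** Suppose that $\mu$ is supported in $B_R$ and $\Theta\le N$. Let $\phi$ be $\rho$-smooth, where $N^{-1}\le\epsilon\le\ell\le\rho\le1$. Then:

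(a) $\langle g,\phi\rangle\prec\Theta\,\omega(\rho)$.

(b) $\langle\mu^{\otimes2},\chi_\epsilon\Gamma\phi\rangle\prec\Theta^2\epsilon N^{-1}\rho^{-7}$.

(c) $\langle\mu^{\otimes2},\Gamma\phi\rangle\prec\Theta^{4/3}\rho^{-5}$.

(d) $\mathcal R_\epsilon(\phi)\prec\Theta^2\rho^{-2}\big((N\epsilon)^{-1}+N^{-1/2}\omega(\rho)\big)$.

(e) There is a function $h$, independent of $\mu$, such that $\rho^5h$ is a probe of scale $\rho$ and
$$\langle\mu^{\otimes2}-f^{\otimes2},\Gamma\phi\rangle-\langle g,h\rangle\prec\Theta^2N^{-1/6}\rho^{-4}.$$

The five estimates use the $L^1$ bounds on $D^k\phi$ only for $k\le10$. The statement that $\rho^5h$ is a probe also holds for $N^{-1}\le\rho<\ell$.

*Proof.* Replace $f$ by $\chi_{R/2}f$. This changes every expression, including $\Theta$, negligibly. Then $\nu=\mu+f\ge|g|$ is supported in $B_R$.

*Preliminary bounds.* For $\ell\le r\le1$ we have $G_r*\nu\le C\Theta$. Hence
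$$\nu(B(x,2r))\le C\Theta r^3.\tag{4.1}$$
For $r'\le r$ we have $\|G_{r'}*g\|_\infty\le C\Theta\omega(r)(r/r')^3$. This follows from the definition of $\Theta$ if $r'\ge\ell$, and from $G_{r'}\le(\ell/r')^3G_\ell$ otherwise. Insert this bound into Taylor's formula
$$\psi=e^{r^2\Delta}(\psi-r^2\Delta\psi)+\int_0^{r^2}\tau\,e^{\tau\Delta}\Delta^2\psi\,d\tau ,$$
applied to $\chi_R\psi$. For every smooth $\psi$ and $\ell\le r\le1$, we get
$$|\langle g,\psi\rangle|\le C\Theta\,\omega(r)\sum_{k\le4}r^k\|D^k\psi\|_{L^1(B_{2R})}.\tag{4.2}$$
This proves (a). Applying (4.2) in each variable gives
$$|\langle g^{\otimes2},\Psi\rangle|\le C\Theta^2\omega(r)^2\sum_{k\le8}r^k\|D^k\Psi\|_{L^1(B_{2R}\times B_{2R})}.\tag{4.3}$$

Let $\phi^{(k)}(v)=\sup_{B(v,2\rho)}|D^k\phi|$. Use (4.1) and the embedding $W^{4,1}\subset L^\infty$ on cubes of size $\rho$. This gives
$$\|D^k\phi\|_{L^\infty(B_{9R})}\prec\rho^{-k-3},\qquad\langle\nu,\phi^{(k)}\rangle\prec\Theta\rho^{-k},\qquad\langle\nu,(\phi^{(k)})^2\rangle\prec\Theta\rho^{-2k-3}.\tag{4.4}$$
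We also use
$$\nabla\phi(v)-\nabla\phi(w)=\int_0^1D^2\phi(w+uz)\,z\,du.\tag{4.5}$$
In particular, for $|z|\le2\rho$,
$$|K\phi|\le C|z|^{-1}\phi^{(2)}(v),\qquad\Gamma\phi\le|z|\,\phi^{(2)}(v)^2 .$$

*Proof of (b).* Use the last inequality, the bound $\nu(B(v,2\ell))\le C\Theta/N$, and (4.4). This proves (b) even with $\nu$ in place of $\mu$.

*Proof of (c).* By (b), the region $|z|\le\ell$ contributes $\prec\Theta^2\ell^2\rho^{-5}\le\Theta^{4/3}\rho^{-5}$. Elsewhere, use
$$\Gamma\phi\le2|z|^{-1}\big(|\nabla\phi(v)|^2+|\nabla\phi(w)|^2\big).$$
By (4.1), for every $d\in(0,1]$,
$$\int_{|z|>\ell}|z|^{-1}\mu(dw)\le C\Theta d^2+d^{-1}.$$
Take $d=\Theta^{-1/3}$ and apply (4.4).

*Proof of (d).* Write
$$\mathcal R_\epsilon(\phi)=-\langle(2\mu-f)\otimes f,\chi_\epsilon K\phi\rangle+\langle g^{\otimes2},(\chi_\ell-\chi_\epsilon)K\phi\rangle+\sum_\lambda\langle g^{\otimes2},\zeta_\lambda K\phi\rangle .$$
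The sum runs over the $O(\log N)$ values $\lambda=2^j\ell\le2R$ with $j\ge0$.

Since $f$ is bounded, the first term is $\prec\Theta\epsilon^2\rho^{-2}\le\Theta\rho^{-2}/(N\epsilon)$. The second is $\prec\Theta^2\rho^{-2}/(N\epsilon)$, by (4.1) and (4.4).

Suppose $\lambda\le\rho$. By (4.5), $\|D^k(\zeta_\lambda K\phi)\|_{L^1(B_{2R}\times B_{2R})}\prec\lambda^{2-k}\rho^{-2}$. So (4.3) at scale $\lambda$ bounds this term by
$$\Theta^2\omega(\lambda)^2\lambda^2\rho^{-2}=\frac{\Theta^2\rho^{-2}}{N\lambda}\le\frac{\Theta^2\rho^{-2}}{N\epsilon}.$$

Suppose $\lambda>\rho$, and put $a_\lambda=\zeta_\lambda a$ and $b_\lambda=\zeta_\lambda b$. The term equals
$$2\big\langle g,\ (a_\lambda*g):D^2\phi+2(b_\lambda*g)\cdot\nabla\phi\big\rangle .$$
By (4.2) at scale $\min(\lambda,1)$,
$$\|D^k(a_\lambda*g)\|_\infty+\lambda\|D^k(b_\lambda*g)\|_\infty\prec\Theta N^{-1/2}\lambda^{-k}.\tag{4.6}$$
Then (4.2) at scale $\rho$ bounds the term by $\Theta^2N^{-1/2}\omega(\rho)\rho^{-2}$.

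*Proof of (e).* Take
$$h=2\chi_R\Big(\nabla\phi\cdot(a*f)\nabla\phi-2\nabla\phi\cdot a*(f\nabla\phi)+\sum_{i,j}a_{ij}*(f\,\partial_i\phi\,\partial_j\phi)\Big).$$
On $B_R$ this equals $2\int\Gamma\phi(\cdot,w)f(w)\,dw$. The Leibniz rule, Young's inequality and the first bound in (4.4) give $\|D^kh\|_{L^1}\prec\rho^{-5-k}$. This does not use $\rho\ge\ell$.

It remains to bound $\langle g^{\otimes2},\Gamma\phi\rangle$. Decompose it with $\chi_\ell$ and the $\zeta_\lambda$.

- By (b) for $\nu$, the $\chi_\ell$ part is $\prec\Theta^2N^{-1}\rho^{-6}$.
- For $\lambda\le\rho$, (4.4) and (4.5) give $\|D^k(\zeta_\lambda\Gamma\phi)\|_{L^1(B_{2R}\times B_{2R})}\prec\lambda^{4-k}\rho^{-7}$. Here the factor with fewer derivatives is estimated in $L^\infty$. By (4.3), this part is again $\prec\Theta^2N^{-1}\rho^{-6}$.
- For $\lambda>\rho$, the part equals
$$2\langle g,\nabla\phi\cdot(a_\lambda*g)\nabla\phi\rangle-2\langle g^{\otimes2},\nabla\phi(v)\cdot a_\lambda(z)\nabla\phi(w)\rangle .$$
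By (4.6), and by (4.2) and (4.3) at scale $\rho$, this is $\prec\Theta^2\big(N^{-1/2}\omega(\rho)\rho^{-5}+\omega(\rho)^2\rho^{-3}\big)$.

Since $\rho\ge\ell$, each of these bounds is $O(\Theta^2N^{-1/6}\rho^{-4})$. ∎

## 5. The local law

For a deterministic family $\phi_s$, Itô's formula gives
$$d\langle g_s,\phi_s\rangle=\langle g_s,(\partial_s+A_s)\phi_s\rangle\,ds+\tfrac12\langle g_s^{\otimes2},K\phi_s\rangle\,ds+dM_s,\tag{5.1}$$
where $M_0=0$ and $d[M]_s=N^{-1}\langle\mu_s^{\otimes2},\Gamma\phi_s\rangle\,ds$. For $\phi_s=P_{s,t}\phi$, the linear term vanishes:
$$\langle g_t,\phi\rangle=\langle g_0,\phi_0\rangle+M_t+\frac12\int_0^t\langle g_s^{\otimes2},K\phi_s\rangle\,ds.\tag{5.2}$$

**Proposition 5.1.** Let $\ell\le r\le1$, and suppose that $\phi_s$ in (5.1) is $\rho_s$-smooth for $s\le t$. For deterministic $\theta\in[1,N]$, put $\mathcal E_t=\{\sup_{s\le t}\Theta_s\le\theta\}$. Then
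$$1_{\mathcal E_t}M_t\prec\theta^{2/3}\omega(r),\qquad1_{\mathcal E_t}\int_0^t\langle g_s^{\otimes2},K\phi_s\rangle\,ds\prec\theta^2N^{-1/9}\omega(r).$$

*Proof.* On $\mathcal E_t$, Lemma 4.1(c) and (3.1) give $[M]_t\prec\theta^{4/3}\omega(r)^2$. The first claim follows from (2.5).

For the second, take $\epsilon=\ell r^{5/3}\in[N^{-1},\ell]$, and split the integrand as
$$\mathcal R_\epsilon(\phi_s)+\langle\mu_s^{\otimes2},\chi_\epsilon K\phi_s\rangle .$$
By Lemma 4.1(d), the integral of the first part is $\prec\theta^2\big((N\epsilon)^{-1}+N^{-1/2}\omega(r)\big)$. By Lemmas 4.1(b) and 2.1(b), the integral of the second part is $\prec\theta(\epsilon N^{-1}r^{-5})^{1/2}$. With our choice of $\epsilon$,
$$(N\epsilon)^{-1}=(\epsilon N^{-1}r^{-5})^{1/2}=(Nr)^{-1/6}\omega(r)\le N^{-1/9}\omega(r).\qquad∎$$

**Proof of (1.5).** We show that $\sup_{t\le T}\Theta_t\prec1$.

Take a product grid of mesh $N^{-20}$ in $(t,x,r)\in[0,T]\times B_N\times[\ell,1]$, including $t=0$. It has polynomially many points. By Lemma 2.1(a) and the smoothness of $G_r$ and $f$, w.o.p. the function $G_r*g_t(x)$ varies by at most $N^{-2}$ on every grid cell. By Lemma 2.3, w.o.p. it is negligible for all $|x|\ge N$.

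At time zero, the variables $G_r(V_i-x)$ are independent, and both their size and their variance are at most $Cr^{-3}$. Bernstein's inequality and a union bound give $\Theta_0\prec1$.

Fix $0<\delta\le1/20$ and let $\theta=N^\delta$. Apply (5.2) with $\phi=G_r(\cdot-x)$. By Lemmas 3.1 and 4.1(a), $\langle g_0,\phi_0\rangle\prec\omega(r)$. By Proposition 5.1, w.o.p. and for large $N$, every grid point satisfies
$$1_{\mathcal E_t}|G_r*g_t(x)|\le N^{\delta/10}\big(\theta^{2/3}+\theta^2N^{-1/9}\big)\omega(r)\le\tfrac14\theta\,\omega(r).$$
On the intersection of these events, $\mathcal E_0$ holds, and $\mathcal E_t$ at one grid time implies it at the next. By induction, $\sup_{t\le T}\Theta_t\le N^\delta$ w.o.p. Since $\delta$ is arbitrarily small, (1.5) follows. ∎

From now on we drop the factors $\Theta$, $\theta$ and $1_{\mathcal E_t}$ in Lemma 4.1 and Proposition 5.1.

## 6. Mean and variance at small scales

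**Proposition 6.1.** If $\phi$ is a probe of scale $r\in[\ell,1]$, then
$$\mathbb E\langle g_t,\phi\rangle\prec N^{-1/9}\,r\,\omega(r),\tag{6.1}$$
$$N\,\mathbb E\langle g_t,\phi\rangle^2-\Sigma_t(\phi,\phi)\prec N^{-1/9}r^{-2}.\tag{6.2}$$
For $N^{-1/2}\le r<\ell$, (6.2) holds with an additional factor $(\ell/r)^{20}$. By polarization, the same bounds hold for $N\,\mathbb E\langle g_t,\phi\rangle\langle g_t,\psi\rangle-\Sigma_t(\phi,\psi)$ when $\phi,\psi$ are probes of scale $r$.

*Proof.* Let $\phi_s=P_{s,t}\phi$ and $X_s=\langle g_s,\phi_s\rangle$, and now take $\epsilon=\ell r^{2/3}$. The variables $X_s$, $\mathcal R_\epsilon(\phi_s)$ and $\langle\mu_s^{\otimes2},\Gamma\phi_s\rangle$ are always bounded by $N^C\langle V(0)\rangle^C$. Hence their $\prec$ bounds also hold in every $L^p$, and the stochastic integrals below have mean zero.

*The mean.* By (5.2) and (2.1),
$$\mathbb EX_t=\mathbb E\int_0^t\Big(\tfrac12\mathcal R_\epsilon(\phi_s)+\mathcal L_\epsilon X_s\Big)ds .$$
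Use Lemma 4.1(d) for the first term, and Lemmas 2.2 and 4.1(b) for the second. This gives
$$\mathbb EX_t\prec\frac1{N\epsilon}+\frac{\omega(r)}{\sqrt N}+\Big(\frac{\epsilon^3}{Nr^5}\Big)^{1/2}=r\,\omega(r)\Big((Nr)^{-1/6}+\frac2{r\sqrt N}\Big).\tag{6.3}$$
Since $r\ge\ell$, this proves (6.1).

*The variance.* We have $\mathcal L_\epsilon(X^2)=2X\mathcal L_\epsilon X+2\mathcal D_\epsilon X$. Itô's formula therefore gives
$$\mathbb EX_t^2=\frac{\operatorname{Var}_{f_0}\phi_0}N+\mathbb E\int_0^t\Big(X_s\mathcal R_\epsilon(\phi_s)+\mathcal L_\epsilon(X_s^2)+\frac1N\langle\mu_s^{\otimes2},(1-\chi_\epsilon)\Gamma\phi_s\rangle\Big)ds .$$
Now $X_s\prec\omega(r)$ and $\mathcal D_\epsilon(X^2)=4X^2\mathcal D_\epsilon X$. The estimates leading to (6.3) therefore show that the first two terms of the integral contribute
$$\prec N^{-1/9}r\,\omega(r)^2=N^{-1-1/9}r^{-2}.$$

In the third term, Lemma 4.1(b) gives $\langle\mu_s^{\otimes2},\chi_\epsilon\Gamma\phi_s\rangle\prec\ell\rho_s^{-4}$. Next use Lemma 4.1(e), and apply (6.1) at time $s$ to the probe $\rho_s^5h$. This gives
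$$\mathbb E\langle\mu_s^{\otimes2}-f_s^{\otimes2},\Gamma\phi_s\rangle\prec N^{-1/9}\rho_s^{-4}.$$
Integrating with (3.1) proves (6.2).

*Scales below $\ell$.* Let $q=\ell/r>1$ and $\bar\rho_s=\max(\rho_s,\ell)$. Up to order ten, $q^{-10}\phi_s$ satisfies the derivative bounds of a $\bar\rho_s$-smooth function. Also $\int_0^t\bar\rho_s^{-k}ds\prec\ell^{2-k}$ for $k\ge2$. We can therefore repeat the proof with $\epsilon=\ell^{5/3}$.

For the mean, this gives the bound (6.1) for scale $\ell$, multiplied by $q^{10}$. For the variance, each estimate that uses only Lemmas 2.2 and 4.1 is multiplied by $q^{20}$. The remaining term satisfies
$$\mathbb E\langle g_s,h\rangle\prec\rho_s^{-5}q^{10}N^{-1/9}\bar\rho_s\le q^{15}N^{-1/9}\bar\rho_s^{-4}.$$
The total error is $\prec q^{20}N^{-1/9}\ell^{-2}\le q^{20}N^{-1/9}r^{-2}$. ∎

## 7. Proofs of Theorems 2–4

### Proof of Theorem 2

*Finite-dimensional distributions.* Fix times $t_j$ and functions $\phi^j\in\mathcal S$, and put $\phi_s=\sum_j1_{s\le t_j}P_{s,t_j}\phi^j$. By (5.2) and Proposition 5.1 with $r=1$,
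$$\sqrt N\sum_j\langle g_{t_j},\phi^j\rangle-Y^N-Z^N_T\prec N^{-1/9}.$$
Here $Y^N=\sqrt N\langle g_0,\phi_0\rangle$, and $Z^N$ is a continuous martingale starting at zero with bracket $\int\langle\mu_s^{\otimes2},\Gamma\phi_s\rangle ds$. By Lemma 4.1(a) and (e),
$$[Z^N]_T\to\sigma^2:=\int_0^T\langle f_s^{\otimes2},\Gamma\phi_s\rangle\,ds\quad\text{in probability}.$$

Stop $Z^N$ when its bracket reaches $\sigma^2+1$. This changes it only on an event of vanishing probability. For the stopped martingale,
$$\mathbb E\exp\big(iY^N+iZ_T^N+\tfrac12[Z^N]_T\big)=\mathbb E\,e^{iY^N}\longrightarrow\exp\big(-\tfrac12\operatorname{Var}_{f_0}\phi_0\big).$$
So the limit is Gaussian with variance $\operatorname{Var}_{f_0}\phi_0+\sigma^2$, which agrees with (1.2).

*Tightness.* Apply (5.1) to a fixed $\phi\in\mathcal S$, and set
$$U_t^N=\sqrt N\Big(\langle g_0,\phi\rangle+\int_0^t\langle g_s,A_s\phi\rangle\,ds+M_t\Big).$$
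The functions $A_s\phi$ are bounded in $C_b^\infty$. By (6.2) and (3.4), the integral term is bounded in $L^2(\Omega;H^1(0,T))$. The bracket of the martingale term converges in probability to a continuous deterministic function. Hence $U^N$ is tight in $C([0,T])$.

Apply Proposition 5.1 to the constant family $\phi$. It shows that $\sqrt N\langle g_t,\phi\rangle-U_t^N\prec N^{-1/9}$, simultaneously on a time grid of mesh $N^{-20}$. By Lemma 2.1(a) and the tightness of $U^N$, this difference tends to zero in probability, uniformly on $[0,T]$.

Thus $\sqrt N\langle g,\phi\rangle$ is tight for every $\phi\in\mathcal S$. By Mitoma's theorem [Mi], this and the convergence of finite-dimensional distributions imply convergence in $C([0,T];\mathcal S')$. ∎

### Proof of Theorem 3

Let $\phi_s=P_{s,t}\phi$ and $\epsilon=\ell N^{-1/200}$. By (3.2), $|D^k\phi_s|\le C_k\langle v\rangle^4$. By (5.2) and exchangeability,
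$$\mathbb E\phi(V_1(t))-\langle f_t,\phi\rangle=\frac12\int_0^t\mathbb E\langle g_s^{\otimes2},K\phi_s\rangle\,ds .$$
We split $K\phi_s$ using $\chi_\epsilon$.

*The near part.* Write
$$\langle g_s^{\otimes2},\chi_\epsilon K\phi_s\rangle=\langle\mu_s^{\otimes2},\chi_\epsilon K\phi_s\rangle-\langle f_s^{\otimes2},\chi_\epsilon K\phi_s\rangle-2\langle g_s,k_s\rangle,$$
where $k_s(v)=\int\chi_\epsilon(z)K\phi_s(v,v-z)f_s(v-z)\,dz$.

By Lemmas 2.2 and 4.1(b), the expected time integral of the first term is $\prec(\epsilon^3/N)^{1/2}=N^{-1-3/400}$.

For the second term, integration by parts gives
$$\langle f_s^{\otimes2},\chi_\epsilon K\phi_s\rangle=-\iint\chi_\epsilon\big(\nabla\phi_s(v)-\nabla\phi_s(w)\big)\cdot a(z)(\nabla_v-\nabla_w)f_s^{\otimes2}=O(\epsilon^4),$$
because both vector factors vanish on the diagonal.

For the third term, differentiating at fixed $z$ shows that $\epsilon^{-2}k_s$ is $1$-smooth. So $\langle g_s,k_s\rangle\prec\epsilon^2N^{-1/2}\le N^{-7/6}$.

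The near part is therefore $O(N^{-1-1/200})$.

*The far part.* By Lemma 3.2 we may enlarge $R\prec1$ so that all weighted $L^2$ norms of $H_s$ outside $B_R\times B_R$ are negligible. Up to negligible errors, both against $\mathbb Eg_s^{\otimes2}$ and against $H_s$, we may then replace $(1-\chi_\epsilon)K\phi_s$ by $\sum_\lambda\Psi_\lambda$, where
$$\Psi_\lambda=\chi_R(v)\chi_R(w)\,\zeta_\lambda(z)\,K\phi_s(v,w),\qquad\lambda=2^j\epsilon\le4R,\quad j\ge0 .$$

Put $r=\min(\lambda,1)$. We claim that there is a uniformly convergent expansion
$$\Psi_\lambda=\sum_nc_n\,\psi_n\otimes\psi_n',\qquad\sum_n|c_n|\prec r^2,\tag{7.1}$$
in which $\psi_n$ and $\psi_n'$ are probes of scale $r$, uniformly in $n$.

Indeed, $|D^k\Psi_\lambda|\prec r^{-1-k}$, and the support of $\Psi_\lambda$ is covered by $\prec r^{-3}$ products of cubes of side $r$. Take a smooth partition of unity at this scale and expand each piece in a Fourier series. Each piece becomes
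$$r^5\sum_{m,m'\in\mathbb Z^3}\gamma_{mm'}\,e_m\otimes e'_{m'} .$$
Here each $e_m$ or $e'_{m'}$ is $r^{-3}$ times a cutoff at scale $r$ times a Fourier mode, and $\gamma_{mm'}\prec(1+|m|+|m'|)^{-p}$ for every $p$. The functions $|\gamma_{mm'}|^{1/3}e_m$ and $|\gamma_{mm'}|^{1/3}e'_{m'}$ are probes uniformly in $m,m'$, and $\sum|\gamma_{mm'}|^{1/3}\prec1$. Taking real and imaginary parts proves (7.1).

Apply Proposition 6.1 to each term of (7.1), and use (3.4). The diagonal contributions sum to $\int\Psi_\lambda(v,v)f_s(v)\,dv=0$. Hence
$$N\,\mathbb E\langle g_s^{\otimes2},\Psi_\lambda\rangle-\langle H_s,\Psi_\lambda\rangle\prec N^{-1/9}(\ell/\epsilon)^{20}=N^{-1/90}.$$
There are $O(\log N)$ scales $\lambda$. Also $\langle H_s,\chi_\epsilon K\phi_s\rangle=O(\epsilon^{1/2})$, by Lemma 3.2 and Cauchy–Schwarz. Adding the near and far parts proves (1.3).

*Correlations.* By exchangeability and (1.3),
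$$\mathbb E\langle g_t,\phi\rangle\langle g_t,\psi\rangle=\frac1N\operatorname{Cov}_{f_t}(\phi,\psi)+\frac{N-1}N\operatorname{Cov}\big(\phi(V_1(t)),\psi(V_2(t))\big)+O(N^{-2}).$$
Now (6.2) and (3.4) give (1.4).

Finally, exchangeability gives
$$\mathbb E\prod_j\phi^j(V_j(t))=\mathbb E\prod_j\langle\mu_t,\phi^j\rangle+O(1/N).$$
Expand $\mu_t=f_t+g_t$. Terms with one factor $g_t$ are $O(1/N)$ by (1.3). Terms with at least two are $O(1/N)$ by (6.2) and Cauchy–Schwarz, since the remaining factors are bounded. ∎

### End of the proof of Theorem 4

Apply (6.2) and (3.4) to $G_r(\cdot-x)$. For $\ell\le r\le1$,
$$N\,\mathbb E|G_r*g_t(x)|^2\le Cr^{-3}\langle x\rangle^{-10}+CN^{-1/10}r^{-2}.$$
Multiply by $\langle x\rangle^6$ and integrate over $|x|\le N^{1/100}$. The remaining region contributes negligibly, by Lemma 2.3 and conservation of energy. Thus
$$\mathbb E\|\langle x\rangle^3\,G_r*g_t\|_{L^2}^2\le C\omega(r)^2.\tag{7.2}$$

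For a $1$-Lipschitz function $h$ with $h(0)=0$,
$$h=(h-e^{2\ell^2\Delta}h)+e^{2\Delta}h-\int_\ell^14r\,G_r*\Delta G_r*h\,dr .$$
The first term is uniformly $O(\ell)$, and $\|\Delta G_r*h\|_\infty\le C/r$. Kantorovich duality gives
$$W_1(\mu_t,f_t)\le C\ell+C\|\langle x\rangle\,G_1*g_t\|_{L^1}+C\int_\ell^1\|G_r*g_t\|_{L^1}\,dr .$$
By (7.2), Cauchy–Schwarz and $\int_\ell^1\omega(r)\,dr\le2\ell$, the expectation is at most $C\ell$.

For $r<\ell$, positivity of $\mu_t$ gives
$$\|G_r*\mu_t\|_{L^2}^2=\langle\mu_t^{\otimes2},G_{\sqrt2r}(v-w)\rangle\le(\ell/r)^3\|G_\ell*\mu_t\|_{L^2}^2 .$$
Together with (7.2), this shows that $\mathbb E\|G_r*g_t\|_{L^2}^2\le C/(Nr^3)$ for all $0<r\le1$. Since
$$\|g\|_{H^{-s}}^2\asymp\int_0^1r^{2s-1}\|G_r*g\|_{L^2}^2\,dr,$$
the Sobolev bound follows for $s>3/2$. ∎
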